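\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newenvironment{proof}{\par\noindent{\bf Proof. }}{$\Box$\par\medskip}
\title{On paradoxical decompositions of compact metric spaces into Borel sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Two subsets of a metric space are congruent if some bijection between them
preserves distances. Banach and Ulam asked whether every compact metric space
has a finitely additive probability measure that is equal on congruent Borel
sets. We show that the answer is negative: there is a compact subset of $\R^3$
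that can be cut into finitely many Borel pieces and reassembled by rigid motions
into two copies of itself.
\end{abstract}

\section{Introduction}

Call a nonempty metric space $X$ {\it paradoxical} if it is the disjoint union
of two sets, each of which can be cut into finitely many Borel pieces congruent
to the pieces of a Borel partition of $X$. The purpose of this paper is to prove
the following theorem.

\begin{Th}\label{main}
There exists a paradoxical compact ultrametric space, and there exists a
paradoxical compact subset of $\R^3$. Neither space has a finitely additive
probability measure on its Borel sets that takes equal values on congruent sets.
\end{Th}

This answers in the negative part (a) of Problem 2 of the Scottish Book
\cite{SB}, posed by Banach and Ulam in 1935. Part (b) asks whether a compact
space can be divided into $n$ congruent Borel parts, and also into $m\neq n$
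Borel parts congruent to them. We show in Section~6 that it can.

The congruences in this problem need not extend to isometries of $X$ onto
itself, so the Haar measure of the isometry group does not solve it. The earlier
results known to us are positive. Mycielski \cite{My} constructed on every
compact metric space a Borel probability measure that is equal on congruent
{\it open} sets. Davies and Ostaszewski \cite{DO} solved the problem for
countable compact spaces, and Bandt and Baraki \cite{BB} for locally homogeneous
ones. The general question is recorded as open in \cite{SB,TW}, and we do not
know of a later solution. The paradoxes of the ball use sets that are not Borel,
although the pieces can have the Baire property \cite{DF}. The planar
paradoxical set of Mazurkiewicz and Sierpi\'nski (see \cite{TW}) and its bounded
version due to Just \cite{Just} are countable, but they are not compact.

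Our examples lie in an ambient space $\Omega$, which is either a compact
ultrametric space or $\R^3$. A {\it motion} is an isometry of $\Omega$ onto
itself, required to preserve orientation if $\Omega=\R^3$. A {\it piecewise
motion} is an injective map, defined on a Borel subset of $\Omega$, that agrees
with a motion on each piece of a finite Borel partition of its domain. Piecewise
motions take Borel sets to Borel sets, and their compositions are piecewise
motions. We will prove the following

\begin{Prop}\label{prop}
For a suitable compact ultrametric space $\Omega$, and also for $\Omega=\R^3$,
there are a nonempty compact set $X\subseteq\Omega$ and piecewise motions
$f_0,f_1:X\to X$ such that $f_0(X)\cap f_1(X)=\emptyset$.
\end{Prop}

Theorem~\ref{main} follows by the usual Schr\"oder--Bernstein argument. Put
$$
B=\bigcup_{k\geq0}f_1^k(f_0(X)),\qquad
f(x)=\begin{cases}f_1(x),&x\in B,\\ x,&x\in X\setminus B.\end{cases}
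\eqno(1)
$$
Since $f_1(B)=B\setminus f_0(X)$, the map $f$ is a piecewise motion of $X$ onto
$X\setminus f_0(X)$. Thus $X$ is paradoxical, and a measure $m$ as in the
theorem would satisfy $m(X)=2m(X)$.

The method resembles the approximation of unimodular groups by finite
quasigroups, due to Glebsky, Gordon and Rubio \cite{GGR}. They cut a compact set
into small cells. The multiplication table of the cells does not obey the
cancellation laws. Using Hilton's work \cite{Hil}, they split every cell into
many points and obtain a table that does obey these laws and projects into the
original one. If this table is partial, they complete it to a quasigroup. We
perform a similar splitting at infinitely many scales. At each scale we prescribe a
rule that sends many cells to one cell, and we make it injective by splitting
the cells at the next scale. Our splittings can be written explicitly, so
Hilton's theorem itself is not needed. They record the history of a point, as in
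Bennett's reversible simulation of computations \cite{Ben}.

The ultrametric case shows this mechanism most clearly and is treated first.
The Euclidean case needs two auxiliary theorems, whose proofs are postponed to
Sections 4 and 5.

\section{A proof of Proposition \ref{prop} for an ultrametric space}

A partial binary operation $\circ$ makes a set a {\it partial quasigroup} if each
equation $a\circ x=b$ or $x\circ a=b$ has at most one solution. In a {\it
quasigroup} the operation is defined everywhere and each of these equations has
exactly one solution. Every finite partial quasigroup is contained in a finite
quasigroup (\cite{Ev}; see also Lemma 5 of \cite{GGR}).

Take the alphabet of four letters $A=\{T,G\}\times\{0,1\}$. Let $W(l)$ be the
set of words in $A$ of length at most $l$. We denote the empty word by $e$ and
the length of $w$ by $|w|$.

\begin{Lm}\label{words}
For every $l\geq1$ there is a finite quasigroup $Q\supseteq W(l)$ in which
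$a\circ w=wa$ for all letters $a$ and all words $w$ with $|w|<l$.
\end{Lm}

\begin{proof}
The word $wa$ determines both $w$ and $a$. So the formula defines a partial
quasigroup on $W(l)$, and we complete it.
\end{proof}

Put $l_1=1$. Given $l_n$, let $Q_n$ be a quasigroup provided by
Lemma~\ref{words} for $l=l_n$, and put
$$
l_{n+1}=2^n+|Q_n|.
$$
Fix a permutation $\pi_n$ of $Q_n$ that consists of a single cycle. Let $\Z_2$
be the group of $2$-adic integers. The sets
$$
U_n=\{z\in\Z_2\ |\ z\equiv2^{n-1}\!\!\pmod{2^n}\},\qquad n\geq1,
$$
form a partition of $\Z_2\setminus\{0\}$.

Let $\Omega=\Z_2\times\prod_{n\geq1}Q_n$. For $x=(z,q_1,q_2,\dots)\in\Omega$ and
$n\geq1$ put
$$
p_n(x)=(z\bmod2^n,\ q_1,\dots,q_n).
$$
For $x\neq x'$ let $d(x,x')=2^{-n}$, where $n$ is the least number with
$p_n(x)\neq p_n(x')$. This is an ultrametric that defines the product topology,
so $\Omega$ is compact. The fibers of $p_n$ are the cells of scale $n$.

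Let $Y=\Z_2\times\{(e,e,\dots)\}$. For $x\notin Y$ let $\ind x$ be the least $n$
such that $q_n\neq e$. Define the following maps of $\Omega$, where $a\in A$.
Each of them changes at most one coordinate.
\begin{itemize}
\item $T$ replaces $z$ by $z+1$.
\item $G$ replaces $q_n$ by $\pi_n(q_n)$ if $z\in U_n$, and fixes $x$ if $z=0$.
\item $S_a$ replaces $q_1$ by $a\circ q_1$.
\item $R_a$ replaces $q_{n+1}$ by $a\circ q_{n+1}$ if $\ind x=n$, and fixes $x$
if $x\in Y$.
\end{itemize}

\begin{Lm}\label{motions}
The maps $T$, $G$, $S_a$ and $R_a$ are motions.
\end{Lm}

\begin{proof}
It is enough to check that each map induces a permutation of the finite set
$p_N(\Omega)$ for every $N$. Such a map preserves distances, and it is onto
because its image is compact and dense. For $T$ and $S_a$ the claim is clear.

Consider $G$. If $z\equiv0\pmod{2^N}$, then $G$ does not change $p_N(x)$.
Otherwise the residue of $z$ determines the number $n\leq N$ with $z\in U_n$.
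The map keeps this residue and permutes the values of $q_n$.

Consider $R_a$. If $q_k=e$ for all $k<N$, then $R_a$ does not change $p_N(x)$.
Otherwise $p_N(x)$ determines $n=\ind x<N$. The map keeps $q_1,\dots,q_n$, and
hence keeps $n$. It permutes the values of $q_{n+1}$, since $Q_{n+1}$ is a
quasigroup.
\end{proof}

Let us explain how these motions will be used. We want to bring a point of index
$n$ closer to $Y$ by erasing $q_n$. For this we apply $T$ until $z$ enters $U_n$,
and then apply $G$ until $q_n=e$. The same two motions serve all $n$, but the
procedure merges different cells of scale $n$. The maps $R_a$ keep their points
apart by writing every step into $q_{n+1}$. Each step can be written with either
of two letters, and this produces the doubling.

Let $\ind x=n$. Let $i\geq0$ be the least integer with $z+i\in U_n$, and let
$j\geq1$ be the least integer with $\pi_n^j(q_n)=e$. The number $t(x)=i+j$
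depends only on $p_n(x)$, and
$$
1\leq t(x)\leq2^n+|Q_n|=l_{n+1}.\eqno(2)
$$
Let $X_n$ be the set of all $x$ of index $n$ such that
$$
q_{n+1}\in W(l_{n+1}),\qquad|q_{n+1}|+t(x)\leq l_{n+1},\qquad
q_k=e\ \mbox{ for }k\geq n+2.\eqno(3)
$$
The set $X_n$ is closed, and its points are within distance $2^{-n}$ of the
compact set $Y$. Therefore
$$
X=Y\cup\bigcup_{n\geq1}X_n
$$
is compact. Divide $X\setminus Y$ into the two relatively open sets
$$
P_T=\{x\in X\setminus Y\ |\ z\notin U_{\ind x}\},\qquad
P_G=\{x\in X\setminus Y\ |\ z\in U_{\ind x}\}.
$$
For $b\in\{0,1\}$ put
$$
f_b(x)=\begin{cases}
S_{(T,b)}(x),&x\in Y,\\
T(R_{(T,b)}(x)),&x\in P_T,\\
G(R_{(G,b)}(x)),&x\in P_G.
\end{cases}\eqno(4)
$$

\begin{Lm}\label{double}
The maps $f_0$ and $f_1$ have the following properties.
\begin{enumerate}
\item $f_b(X)\subseteq X$.
\item The point $f_b(x)$ determines both $b$ and $x$.
\end{enumerate}
\end{Lm}

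\begin{proof}
1). If $x\in Y$, then the coordinate $q_1$ of $f_b(x)$ is a word of one letter
and all later coordinates are $e$. So $f_b(x)\in X_1$ by (2).

Let $x\in X_n$. By (2) and (3) we have $|q_{n+1}|<l_{n+1}$. Hence the map $R_a$
in (4) appends the letter $a$ to the word $q_{n+1}$, and it does not change
$t(x)=i+j$. If $x\in P_T$, then $T$ decreases $i$ by one. If $x\in P_G$ and
$j>1$, then $G$ decreases $j$ by one. In both cases the index and the sum
$|q_{n+1}|+t(x)$ are preserved, so $f_b(x)\in X_n$.

If $x\in P_G$ and $j=1$, then $G$ replaces $q_n$ by $e$. The new word $q_{n+1}$
is nonempty, so $f_b(x)$ has index $n+1$. All its later coordinates are $e$, and
(2) for $n+1$ gives $f_b(x)\in X_{n+1}$.

2). Consider the last coordinate $q_k\neq e$ of $f_b(x)$. We have just seen that
it is a word ending with the letter used in (4). Moreover, $k=1$ if $x\in Y$,
and $k=n+1\geq2$ if $x\in X_n$. Thus $k$ and this letter determine $b$ and the
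line of (4) that was applied. The corresponding motion is invertible, so $x$ is
determined too.
\end{proof}

Lemmas \ref{motions} and \ref{double} prove Proposition~\ref{prop} in the
ultrametric case.

\begin{rem}
Each piece $P$ in (4) is open or closed in $X$. So $P$ is the difference of the
compact sets $\overline P$ and $\overline P\setminus P$, and the motion applied
to $P$ takes both of them into $X$. Consequently no finitely additive Borel
probability measure on $X$ is equal even on all pairs of congruent {\rm compact}
sets. In Mycielski's theorem, open sets cannot be replaced by closed ones.
\end{rem}

\section{Proof of Proposition \ref{prop} in the Euclidean case}

We write $\R^3=\C\times\R$. The real coordinate will be driven towards a thin
compact set by a rule that is not injective. The complex coordinate will record
the steps. The rule is supplied by the next theorem, proved in Section~4.

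\begin{Th}\label{line}
There exist a finite set $\Sigma\subset\R$, a nonempty compact set $K\subset\R$
and compact sets $I_0=[-1,1],I_1,I_2,\ldots\subset\R$ such that
\begin{enumerate}
\item $\lambda_1K+\lambda_2K+\lambda_3K$ has Lebesgue measure zero for all
$\lambda_1,\lambda_2,\lambda_3\in\R$;
\item for every $k$ and every $h\in I_k$ there is $\sigma\in\Sigma$ with
$h+\sigma\in I_{k+1}$;
\item $\max_{h\in I_k}\dist(h,K)\to0$ as $k\to\infty$.
\end{enumerate}
\end{Th}

Fix these sets, and put
$$
\rho=\frac{3+4i}{5},\qquad L=\{z\in\C\ |\ \re z\in K\}.
$$
Now let $A$ be an arbitrary finite alphabet. For $\tau=(\tau_a)\in\C^A$ consider
the rotations $r_a(z)=\rho z+\tau_a$ of the plane. Maps of this kind also
underlie the examples of Mazurkiewicz--Sierpi\'nski and Just. Let $L_\tau$ be the
union of $L$ and its images under all finite compositions of the maps $r_a$.

In Lemma~\ref{double} a point determined the last letter of its history. The
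following substitute, proved in Section~5, leaves at most two possibilities for
this letter.

\begin{Th}\label{generic}
For almost every $\tau\in\C^A$, each point of $\C$ belongs to $r_a(L_\tau)$ for
at most two letters $a$.
\end{Th}

Let $\Delta\subset\C$ be the closed unit disc and let $Y=\Delta\times K$. The
cyclic permutation of coordinates $\omega(u+iv,h)=(h+iu,v)$ is a motion. Put
$Z_0=\omega(Y)$. Then $Z_0\subseteq L\times I_0$.

Choose $R\geq1$ such that $|z|\leq R$ for all $(z,h)\in Z_0$. Cover the disc
$|z|\leq R$ by open discs $D_1,\dots,D_m$ of radius $1/2$, and take
$$
A=\Sigma\times\{1,\dots,m\}\times\{1,2,3,4\}.
$$
The conditions $\tau_a\in D_p$ for $a=(\sigma,p,c)$ define a nonempty open subset
of $\C^A$. Fix a point $\tau$ of this subset for which the conclusion of
Theorem~\ref{generic} holds. For $a=(\sigma,p,c)$ define the motion
$$
s_a(z,h)=(\rho z+\tau_a,\ h+\sigma).
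$$
Finally, put
$$
Z_{k+1}=(\Delta\times I_{k+1})\cap\bigcup_{a\in A}s_a(Z_k),\qquad
Z=\bigcup_{k\geq0}Z_k,\qquad V=Y\cup Z.
$$
Each $Z_k$ is compact. By Theorem~\ref{line}~(3), the distance from the points of
$Z_k$ to $Y$ tends to zero uniformly as $k\to\infty$. Hence $V$ is compact.

\begin{Lm}\label{degrees}
The Borel set $Z$ has the following properties.
\begin{enumerate}
\item For every $x\in Z$ there are at least four letters $a$ with $s_a(x)\in Z$.
\item For every $y\in Z$ there are at most two letters $a$ with $y\in s_a(Z)$.
\end{enumerate}
\end{Lm}

\begin{proof}
1). Let $x=(z,h)\in Z_k$. Then $|z|\leq R$ and $h\in I_k$. Choose $\sigma$ with
$h+\sigma\in I_{k+1}$ and $p$ with $-\rho z\in D_p$. For each of the four letters
$a=(\sigma,p,c)$ we have $|\rho z+\tau_a|<1$, and so $s_a(x)\in Z_{k+1}$.

2). By construction $Z\subseteq L_\tau\times\R$. Thus
$s_a(Z)\subseteq r_a(L_\tau)\times\R$, and the choice of $\tau$ applies.
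\end{proof}

We remove the remaining ambiguity by splitting every point into two. Fix a
vector $\xi\in\R^3$ longer than the diameter of $V$. For $B\subseteq V$ let
$B^{(n)}$ be the union of the disjoint translates $B+j\xi$, $0\leq j<n$. Write
$B\preceq B'$ if there is a piecewise motion of $B$ into $B'$.

\begin{Lm}\label{four}
$Z^{(4)}\preceq Z^{(2)}$.
\end{Lm}

\begin{proof}
Order the alphabet. Given $x\in Z$ and $0\leq j\leq3$, let $a$ be the $(j+1)$-th
letter for which $s_a(x)\in Z$, and put $y=s_a(x)$. Let $j'$ be the number of
letters $a'<a$ with $y\in s_{a'}(Z)$. By Lemma~\ref{degrees} the letter $a$
exists and $j'\in\{0,1\}$. Send $x+j\xi$ to $y+j'\xi$.

The image determines $y$ and $j'$. These determine $a$, then $x$, and then $j$.
So the map is injective. The points with a given triple $(j,a,j')$ form a Borel
set, and on this set the map is a motion.
\end{proof}

Applying Lemma~\ref{four} to each half of $Z^{(8)}$, we get
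$Z^{(8)}\preceq Z^{(4)}$. Also $V\preceq Z^{(2)}$: leave $Z$ in place, and send
$x\in Y\setminus Z$ to $\omega(x)+\xi$. Therefore
$$
V^{(4)}\preceq Z^{(8)}\preceq Z^{(4)}\preceq Z^{(2)}\subseteq V^{(2)}.
$$
Put $X=V^{(2)}$. This set is compact, and $V^{(4)}$ is the disjoint union of $X$
and $X+2\xi$. If $F:V^{(4)}\to X$ is a piecewise motion, then $f_0(x)=F(x)$ and
$f_1(x)=F(x+2\xi)$ satisfy Proposition~\ref{prop}. $\Box$

\begin{rem}
The example lies in $\R^n$ for every $n\geq3$. No nonempty subset of the line is
paradoxical, even with arbitrary pieces \cite{TW}. We do not know whether the
plane contains a paradoxical compact set.
\end{rem}

\section{Proof of Theorem \ref{line}}

We need a walk with finitely many possible steps that can make arbitrarily small
displacements while staying in a thin set. Thin sets carrying walks of this type
were studied on the circle by Katznelson \cite{Katz}. Here we obtain one from a
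substitution. Put
$$
\sigma_j=2^{j/20}\quad(0\leq j\leq19),\qquad
\Sigma=\{\pm\sigma_0,\dots,\pm\sigma_{19}\},\qquad\mu=2^{1/20}-1.
$$
Since $(1+\frac1{27})^{20}>1+\frac{20}{27}+\frac{190}{729}>2$, we have
$$
0<27\mu<1.\eqno(5)
$$
Define a substitution $\varphi$ on finite sequences of elements of $\Sigma$ by
$$
\varphi(\sigma_j)=(\sigma_{j+1},-\sigma_j)\quad(j<19),\qquad
\varphi(\sigma_{19})=(\sigma_0,\sigma_0,-\sigma_{19}).
$$
The sequence $\varphi(-\sigma_j)$ is obtained by changing all signs in
$\varphi(\sigma_j)$, and $\varphi$ acts on longer sequences term by term. It
multiplies the sum of a sequence by $\mu$ and its length by at most $3$.

Let $F_k$ be the set of the sums of all initial segments, including the empty
and the full one, of the sequences $\varphi^j(\sigma)$ with $\sigma\in\Sigma$ and
$0\leq j\leq k$. These sets increase with $k$, are symmetric, contain $0$, and
satisfy
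$$
|F_k|\leq40\sum_{j=0}^k(3^j+1)\leq120\cdot3^k.
$$

\begin{Lm}\label{cover}
The closure $K$ of $\bigcup_kF_k$ is compact, and there is a constant $C$ such
that $K\subseteq F_k+[-C\mu^k,C\mu^k]$ for all $k$.
\end{Lm}

\begin{proof}
Let $j\geq k$. An initial segment of
$\varphi^j(\sigma)=\varphi^k(\varphi^{j-k}(\sigma))$ consists of a sequence
$\varphi^k(u)$, where $u$ is an initial segment of $\varphi^{j-k}(\sigma)$,
followed by an initial segment of some $\varphi^k(\sigma')$. Hence
$$
F_n\subseteq F_k+\mu^kF_{n-k}\qquad(n\geq k).\eqno(6)
$$
Put $C=(1-\mu)^{-1}\max F_1$. Induction on $n$, using (6) with $k=1$, gives
$F_n\subseteq[-C,C]$. Now (6) shows that every $F_n$ lies in the compact set
$F_k+[-C\mu^k,C\mu^k]$.
\end{proof}

By Lemma~\ref{cover}, the set $\lambda_1K+\lambda_2K+\lambda_3K$ is covered by at
most $120^3\cdot27^k$ intervals of length
$2C\mu^k(|\lambda_1|+|\lambda_2|+|\lambda_3|)$. Their total length tends to zero
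by (5). This proves statement 1.

It remains to construct the sets $I_n$. Let $k\geq1$ and let $c_1,\dots,c_N$ be
the successive partial sums of $\varphi^k(\sigma_0)$. Then $c_N=\mu^k$ and
$\pm c_j\in K$. A {\it round of order $k$} that starts from $[-r,r]$ is the list
of sets
$$
([0,r]-c_j)\cup([-r,0]+c_j),\qquad j=1,\dots,N-1,
$$
followed by the interval $[-r',r']$, where $r'=\max\{\mu^k,r-\mu^k\}$. This last
interval contains $[0,r]-c_N$ and $[-r,0]+c_N$. So every point of the starting
interval, and of each set before the last, can be moved into the next set by
adding an element of $\Sigma$.

If we start with $r=\mu^{k-1}$, then finitely many consecutive rounds of order
$k$ lead to $r=\mu^k$. All sets in these rounds lie within distance $\mu^{k-1}$
of $K$. Start from $I_0=[-1,1]$, perform these rounds for $k=1,2,\dots$, and let
$I_1,I_2,\dots$ be the sets in the order in which they occur. Statements 2 and 3
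follow. $\Box$

\section{Proof of Theorem \ref{generic}}

For a nonempty word $w=a_1\dots a_k$ put $r_w=r_{a_k}\circ\dots\circ r_{a_1}$.
The set $r_a(L_\tau)$ is the union of the sets $r_w(L)$ over all words ending
with $a$. There are countably many triples of words, so it is enough to prove
the following

\begin{Lm}\label{three}
Let $w_1,w_2,w_3$ be nonempty words with pairwise different last letters. Then
$r_{w_1}(L)\cap r_{w_2}(L)\cap r_{w_3}(L)=\emptyset$ for almost every $\tau$.
\end{Lm}

\begin{proof}
For $w=a_1\dots a_k$ we have
$r_w(z)=\rho^k\bigl(z+\sum_{j=1}^k\rho^{-j}\tau_{a_j}\bigr)$. Therefore
$$
z\in r_w(L)\iff\re(\rho^{-k}z)-d_w(\tau)\in K,\qquad\mbox{where }
d_w(\tau)=\re\sum_{j=1}^k\rho^{-j}\tau_{a_j}.\eqno(7)
$$
Let $k_s$ be the length of $w_s$. The field $\Q(i)$ has dimension two over $\Q$,
so there are rational numbers $\lambda_1,\lambda_2,\lambda_3$, not all zero, with
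$\sum_s\lambda_s\rho^{-k_s}=0$. We fix them independently of $\tau$. If the three
sets have a common point, then (7) gives
$$
-\sum_{s=1}^3\lambda_sd_{w_s}(\tau)\in\lambda_1K+\lambda_2K+\lambda_3K.\eqno(8)
$$
The set on the right has measure zero by Theorem~\ref{line}~(1). The expression
on the left is a real linear functional of $\tau$. If this functional is
nonzero, then (8) fails for almost every $\tau$, as required.

Write $\sum_s\lambda_sd_{w_s}(\tau)=\re\sum_{a\in A}c_a\tau_a$. Here $c_a$ is the
sum of the terms $\lambda_s\rho^{-j}$ over all pairs $(s,j)$ such that the $j$-th
letter of $w_s$ is $a$. We show that some $c_a$ is nonzero by a divisibility
argument like those used to construct free groups of rotations \cite{TW}.

Let $v$ be the valuation of $\Q(i)$ at the Gaussian prime $2+i$, with
$v(0)=\infty$. Since $\rho=(2+i)/(2-i)$, we have $v(\rho)=1$. Choose $s$ for
which $v(\lambda_s)-k_s$ is least, and let $a$ be the last letter of $w_s$. Then
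$\lambda_s\rho^{-k_s}$ is a nonzero term of $c_a$. Any other term
$\lambda_{s'}\rho^{-j}$ of $c_a$ has $j<k_{s'}$, because the three last letters
are different. Its valuation is at least
$$
v(\lambda_{s'})-k_{s'}+1>v(\lambda_s)-k_s.
$$
So exactly one term of $c_a$ has the least valuation, and $c_a\neq0$.
\end{proof}

This completes the proofs of Theorem~\ref{generic}, Proposition~\ref{prop} and
Theorem~\ref{main}.

\section{Partitions into congruent parts}

We finish with part (b) of the problem of Banach and Ulam. Here each part has to
be moved by a single congruence, without further cutting.

\begin{Th}\label{fractions}
There is a nonempty compact ultrametric space $E$ that has a partition into four
Borel sets and a partition into eight Borel sets such that all twelve sets are
congruent.
\end{Th}

\begin{proof}
Let $X$ be the space of Section~2. By (4) the map $f_0$ has three pieces, and the
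map $f$ defined in (1) has at most four. Let $H=(\Z/2\Z)\times(\Z/4\Z)$. Allowing
empty sets, denote the pieces of $f_0$ by $P_{(0,j)}$ and the pieces of $f$ by
$P_{(1,j)}$, where $j\in\Z/4\Z$. Let $P'_u$ be the image of $P_u$ under the
corresponding map. Then
\begin{itemize}
\item $P'_u$ is congruent to $P_u$ for every $u\in H$;
\item for each $b$, the four sets $P_{(b,j)}$ form a partition of $X$;
\item the eight sets $P'_u$ form a partition of $X$.
\end{itemize}

Let $E=X\times H$. Give each copy $X\times\{g\}$ the metric of $X$, and let the
distance between points of different copies be $1$. The diameter of $X$ is at
most $1/2$, so $E$ is a compact ultrametric space. We distribute the pieces among
the copies according to the addition table of $H$, which is a Latin square:
$$
E_j=\bigcup_{u\in H}P_u\times\{u+(0,j)\}\quad(j\in\Z/4\Z),\qquad
E'_g=\bigcup_{u\in H}P'_u\times\{u+g\}\quad(g\in H).
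$$
The trace of $E_j$ on the copy with index $(b,c)$ is $P_{(b,c-j)}$. Hence the
four sets $E_j$ form a partition of $E$. The trace of $E'_g$ on the copy with
index $h$ is $P'_{h-g}$. Hence the eight sets $E'_g$ also form a partition of
$E$.

Each of the twelve sets consists of one congruent copy of every $P_u$, and these
lie in different copies of $X$. All distances between different pieces equal
$1$. So the congruences between corresponding pieces combine into a congruence
between any two of the twelve sets.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} C.~Bandt and G.~Baraki, Metrically invariant measures on locally
homogeneous spaces and hyperspaces, {\it Pacific J. Math.} 121 (1986), 13--28.

\bibitem{Ben} C.~H.~Bennett, Logical reversibility of computation, {\it IBM J.
Res. Develop.} 17 (1973), 525--532.

\bibitem{DO} R.~O.~Davies and A.~J.~Ostaszewski, Denumerable compact metric
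spaces admit isometry-invariant finitely additive measures, {\it Mathematika} 26
(1979), 184--186.

\bibitem{DF} R.~Dougherty and M.~Foreman, Banach--Tarski decompositions using
sets with the property of Baire, {\it J. Amer. Math. Soc.} 7 (1994), 75--124.

\bibitem{Ev} T.~Evans, Embedding incomplete latin squares, {\it Amer. Math.
Monthly} 67 (1960), 958--961.

\bibitem{GGR} L.~Yu.~Glebsky, E.~I.~Gordon and C.~J.~Rubio, On approximation of
topological groups by finite algebraic systems.~II, arXiv preprint, 2003.

\bibitem{Hil} A.~J.~W.~Hilton, The reconstruction of Latin squares with
applications to school timetabling and to experimental design, {\it Math.
Programming Stud.} 13 (1980), 68--77.

\bibitem{Just} W.~Just, A bounded paradoxical subset of the plane, {\it Bull.
Polish Acad. Sci. Math.} 36 (1988), 1--3.

\bibitem{Katz} Y.~Katznelson, On $\alpha\beta$-sets, {\it Israel J. Math.} 33
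(1979), 1--4.

\bibitem{SB} R.~D.~Mauldin (ed.), {\it The Scottish Book}, 2nd ed.,
Birkh\"auser, 2015.

\bibitem{My} J.~Mycielski, Remarks on invariant measures in metric spaces, {\it
Colloq. Math.} 32 (1974), 105--112.

\bibitem{TW} G.~Tomkowicz and S.~Wagon, {\it The Banach--Tarski Paradox}, 2nd
ed., Cambridge University Press, 2016.

\end{thebibliography}

\bigskip

2020 {\it Mathematics Subject Classification}. Primary 28C10; Secondary 28A05,
54E45, 20N05.

\end{document}
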